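# CLASSIFIABLE $C^*$-ALGEBRAS AS CROSSED PRODUCTS BY MINIMAL HOMEOMORPHISMS AND BY PARTIAL ACTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unital classifiable $C^*$-algebras that are crossed products by a minimal homeomorphism, or by a single partial homeomorphism, are determined in terms of $K$-theory and traces. An obstruction appears in $K_0$, and it is shown to disappear for partial actions of a fixed amenable group. Consequently every unital classifiable $C^*$-algebra is the crossed product of a commutative $C^*$-algebra by a partial action, and hence by an inverse semigroup action, with no twist.

## 1. Introduction

Exel [15] defined the crossed product by a partial automorphism, and McClanahan [25] extended it to partial actions of discrete groups. Sieben [28] showed that all these algebras are crossed products by actions of inverse semigroups. Such constructions can describe a noncommutative algebra by a dynamical system on an ordinary space, so one wants to know which algebras have such a description. We answer this for the unital algebras covered by the Elliott classification theorem.

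Herman, Putnam and Skau [20] found the invariants of minimal homeomorphisms of the Cantor set, and Exel [16] obtained the AF algebras from partial homeomorphisms. The closest work to ours is that of Deeley, Putnam and Strung [11], [12]. They obtained the Jiang–Su algebra $\mathcal Z$ from a partial homeomorphism. They also obtained two further families: one has $K_0=\mathbf Z\oplus N$ and finitely many extreme traces, and the other has real rank zero. Li [23] proved that every classifiable algebra comes from a *twisted* étale groupoid, the twist being used to produce torsion in $K_0$. In the purely infinite case, Buss and Kranz [6] give models by partial actions. See [18] and [27] for surveys.

In Section 2 we find an obstruction. If $A$ is the crossed product by a partial homeomorphism of a compact space, then $K_0(A)$ is the direct sum of a torsion free group containing $[1]$ and a group on which all traces vanish.

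In Section 3 we construct extensions of minimal systems, and in Section 4 we use them to show that there is no other obstruction. A unital stably finite classifiable algebra comes from a partial homeomorphism exactly when its $K_0$ splits in this way. It comes from a minimal homeomorphism exactly when, in addition, $\mathbf Z$ is a direct summand of its $K_1$.

Section 5 prepares the case in which $K_0$ does not split. In Section 6 we prove that every unital stably finite classifiable algebra is a partial crossed product $C(X)\times_\alpha G$, for one fixed amenable group $G$. In particular every unital classifiable algebra is the algebra of an untwisted étale groupoid.

## 2. Partial homeomorphisms

This section contains the obstruction, Theorem 2.4, and the standard facts that we use. Spaces are metrizable and cohomology is Čech cohomology.

**Definition 2.1.** An *invariant* is a tuple $(G_0,u,G_1,T,\rho)$, where $G_0$ and $G_1$ are countable abelian groups, $u\in G_0$, $T$ is a nonempty metrizable Choquet simplex, and $\rho:G_0\to{\rm Aff}(T)$ is a homomorphism with $\rho(u)=1$. It is *split* if $G_0=H\oplus N$, where $H$ is torsion free, $u\in H$ and $\rho(N)=0$.

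A unital $C^*$-algebra $A$ is *classifiable* if it is simple, separable, nuclear and $\mathcal Z$-stable and satisfies the UCT. If $A$ is also stably finite, then $K_0(A)$, $[1]$, $K_1(A)$, the tracial states and their pairing with $K_0(A)$ form an invariant. The classification theorem says that this invariant determines $A$ up to isomorphism; see [13], and [7] for this formulation.

All our groupoids are Hausdorff, étale and amenable, so their algebras are nuclear and satisfy the UCT [31]. Suppose that such a groupoid is minimal, has compact unit space and has an invariant probability measure. Suppose also that the isotropy is trivial almost everywhere for every such measure. Then its algebra is simple, and the tracial states correspond to these measures.

**Definition 2.2.** Let $X$ be compact and let $\theta:U\to V$ be a homeomorphism between open subsets of $X$. We write $C(X)\times_\theta\mathbf Z$ for the crossed product of [15]. The *mapping torus* $\Omega$ of $\theta$ is the spectrum of
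$$\{\xi\in C([0,1],C(X)):\ \xi_1\in C_0(U),\ \xi_0=\xi_1\circ\theta^{-1}\in C_0(V)\}.$$
For a unitary matrix $w$ over $C_0(\Omega)^+$, let ${\rm var}\,w(x)$ be the increase of $\frac1{2\pi}\arg\det w_s(x)$ as $s$ runs from $0$ to $1$.

For automorphisms, the trace formula below goes back to Connes and to Exel [14].

**Proposition 2.3.** *Let $A=C(X)\times_\theta\mathbf Z$. There are isomorphisms $\Psi:K^{j+1}(\Omega)\to K_j(A)$, natural under restrictions of $\theta$ and under factor maps, with $\Psi[e^{2\pi is}]=[1]$. If a bounded trace $\tau$ on $A$ restricts to the measure $\mu$ on $X$, then*
$$\tau(\Psi[w])=\int_X{\rm var}\,w\,d\mu .$$

*Proof.* Let $v\in A^{**}$ be the partial isometry implementing $\theta$. To $\xi\in C_0(\Omega)$ we assign a loop in $M_2(A)$ made of three paths.

- The first is $\xi_s\otimes e_{11}$.
- The second is $c_t\xi_1c_t^*$ for $0\le t\le\pi/2$, where $c_t$ is the column $(\cos t,\ v\sin t)$. It ends at $\xi_0\otimes e_{22}$.
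- The third returns to $\xi_0\otimes e_{11}$ by a scalar rotation.

This is a homomorphism $C_0(\Omega)\to C(\mathbf T)\otimes M_2(A)$. Let $\Psi$ be the induced map followed by the projection $K_{j+1}(C(\mathbf T)\otimes A)\to K_j(A)$. Naturality is clear.

We compare the six-term sequence of
$$0\to C_0((0,1)\times X)\to C_0(\Omega)\to C_0(U)\to0$$
with Exel's sequence [15, Theorem 7.1]
$$\cdots\to K_j(C_0(U))\xrightarrow{\,1-\theta_*\,}K_j(C(X))\to K_j(A)\xrightarrow{\ \partial\ }K_{j+1}(C_0(U))\to\cdots.$$
The boundary map of the first sequence is $\pm(1-\theta_*)$. On the ideal, $\Psi$ is Bott periodicity followed by the inclusion $C(X)\subset A$. In particular $\Psi[e^{2\pi is}]=[1]$.

The map $\partial$ comes from the Toeplitz extension. If $\tilde v$ is the lift of $v$, then $C_0(U)$ is embedded as a full corner of the Toeplitz ideal by $a\mapsto a\circ\theta^{-1}-\tilde va\tilde v^*$. Replacing $v$ by $\tilde v$ lifts the loop of a unitary $w$ to a path of unitaries. The endpoints of this path differ by the image of $w_1$ under the corner embedding. Hence $\partial\Psi[w]=\pm[w_1]$. The same computation for the suspension of $C(X)$ treats the other degree. By the five lemma $\Psi$ is an isomorphism.

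The trace of the class of a piecewise smooth loop $z$ of unitaries is $\frac1{2\pi i}\int\tau(z'z^*)$. The first path contributes $\int{\rm var}\,w\,d\mu$. The other two are conjugations of a fixed unitary and contribute nothing. □

**Theorem 2.4.** *The algebra $A=C(X)\times_\theta\mathbf Z$ has a tracial state, and its invariant is split. If $U=V=X$, then $\mathbf Z$ is a direct summand of $K_1(A)$.*

*Proof.* Averaging over a finite orbit, or over longer and longer orbit segments, gives an invariant probability measure.

Let $H$ be the group of pointed homotopy classes of maps from the one-point compactification of $\Omega$ to $\mathbf T$. It is a first cohomology group, so it is torsion free. The determinant is a left inverse of $H\to K^1(\Omega)$, so $K^1(\Omega)=H\oplus\ker(\det)$. By Proposition 2.3, $\Psi(H)$ contains $[1]$ and every trace vanishes on $\Psi(\ker(\det))$.

If $U=V=X$, then $\Omega$ is compact, and the rank at a point maps $K_1(A)\cong K^0(\Omega)$ onto $\mathbf Z$. □

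By a *system* we mean a minimal homeomorphism $\alpha$ of an infinite compact space $X$. We write $M(X)$ for its simplex of invariant probability measures. Its mapping torus is $\Omega=X\times[0,1]/(x,1)\sim(\alpha x,0)$, and we identify $X$ with $X\times\{0\}$.

For closed $D\subset X$, let $A_D$ be the crossed product by $\alpha:X\setminus\alpha^{-1}D\to X\setminus D$. This is Putnam's orbit-breaking algebra [26], and its mapping torus is $\Omega\setminus D$. For a point $y$ we therefore have
$$K_0(A_y)=K_0(A_\emptyset)=K^1(\Omega),\qquad K_1(A_y)=\tilde K^0(\Omega),\qquad K_1(A_\emptyset)=\mathbf Z\oplus\tilde K^0(\Omega).\tag{1}$$
Both $A_y$ and $A_\emptyset$ are simple with trace simplex $M(X)$. If $X$ is finite dimensional, both are $\mathcal Z$-stable [30], [2], and hence classifiable.

## 3. Extensions of systems

We need four ways of extending a system. Proposition 3.2 prescribes the invariant measures. Propositions 3.3, 3.5 and 3.6 change the topology and leave the measures alone.

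**Definition 3.1.** A subset of a system is *null* if it has measure zero for every invariant measure. A system has the *small boundary property* if the open sets with null boundary form a basis. An extension of systems $\pi:X'\to X$ is *good* if $X'$ has the small boundary property and $\pi_*:M(X')\to M(X)$ is bijective.

Finite dimensional systems have the small boundary property [24]. The inverse limit of a sequence of good extensions is good. A homeomorphism is minimal as soon as all its invariant probability measures have full support.

The next construction is a dynamical form of Thomsen's construction of interval algebras with prescribed traces [29].

**Proposition 3.2.** *Let $(X_0,\beta)$ be a finite dimensional uniquely ergodic system, and let $T$ be a nonempty metrizable Choquet simplex. There is a finite dimensional system $X$ extending $X_0$ with $M(X)\cong T$. Moreover, the preimage of each closed $F\subset X_0$ has the same cohomology as $F$.*

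*Proof.* The simplex $T$ is the trace simplex of a simple unital AF algebra [4]. So $T=\varprojlim(\Delta_n,a_n)$, where the $\Delta_n$ are finite dimensional simplices and $a_n$ maps $\Delta_{n+1}$ affinely into the relative interior of $\Delta_n$.

Choose a path $\lambda_n:[0,1]\to\Delta_n$ through all the vertices. There is an affine map $\nu_n$ from $\Delta_{n+1}$ to the probability measures of full support on $[0,1]$ such that
$$\int\lambda_n\,d\nu_n(\sigma)=a_n(\sigma).$$
Indeed, at each vertex $\sigma$ take a small multiple of Lebesgue measure plus suitable atoms.

Let $q_n(\cdot,y)$ be the nondecreasing map of $[0,1]$ onto itself that carries Lebesgue measure to $\nu_n(\lambda_{n+1}(y))$. Since the supports are full, $q_n$ is jointly continuous. Let $m$ be the invariant measure of $X_0$ and put
$$B=X_0\times[0,1],\qquad\gamma=\beta\times{\rm id},\qquad m_n(\sigma)=m\times\nu_n(\sigma).$$
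The $\gamma$-invariant measures are the products $m\times\nu$.

There are continuous $s:X_0\to[0,1]$ with $\|s\circ\beta-s\|$ arbitrarily small and $s_*m$ arbitrarily close to Lebesgue measure. To get one, take the normalized height in a very tall Rokhlin tower, approximate it in $L^1(m)$ by a continuous function, and average over a much shorter stretch of the orbit. Along a sequence of such functions, every limit point of $({\rm id},s)_*m$ is $\gamma$-invariant. It is therefore the product of $m$ and Lebesgue measure.

Put $\pi_n(b,y)=(b,q_n(s(b),y))$. Given a finite set $\mathcal F_n\subset C(B)$ and $\epsilon_n>0$, we can thus choose $s$ so that for every $f\in\mathcal F_n$
$$\|f\pi_n\gamma^{\pm1}-f\gamma^{\pm1}\pi_n\|<\epsilon_n,\tag{2}$$
$$\|f\pi_n-\hat f-(g_f\gamma-g_f)\|<\epsilon_n\quad\hbox{for some }g_f\in C(B).\tag{3}$$
Here juxtaposition is composition and $\hat f(b,y)=m_n(\lambda_{n+1}(y))(f)$. To obtain (3), note that $f\pi_n-\hat f$ has small integral for every $\gamma$-invariant measure, so its long ergodic averages are uniformly small.

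We choose $\mathcal F_n$, $\epsilon_n$, $\pi_n$ inductively, in this order, subject to the following requirements.

- $\mathcal F_{n+1}$ contains the coordinates of $\lambda_{n+1}$ and the functions $f\pi_n$, $f\gamma^{\pm1}\pi_n$, $g_f$ for $f\in\mathcal F_n$.
- For every $n$ and every $f$ in a fixed countable set, $f\pi_n\cdots\pi_{k-1}\in\mathcal F_k$ for large $k$. This set is dense in $C(B)$, and each nonempty member of a countable basis of $B$ is $\{f>0\}$ for some $f\ge0$ in it.
- $\epsilon_{n+1}\le\epsilon_n/2$ and $\epsilon_n\dim\Delta_n\to0$.
- $m_n(\sigma)(f)>3\epsilon_n$ for all $\sigma$ and all nonzero $f\geq0$ in $\mathcal F_n$.

Let $X=\varprojlim(B,\pi_n)$, with projections $p_n$. The assertions about dimension and cohomology are clear. By (2), the formula
$$(fp_n)\alpha=\lim_k f\pi_n\cdots\pi_{k-1}\gamma p_k$$
defines a homeomorphism $\alpha$ over $\beta$. Its inverse is obtained in the same way from $\gamma^{-1}$. For $f\in\mathcal F_n$ we have $\|fp_n\alpha-f\gamma p_n\|\le2\epsilon_n$.

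For $\tau=(\tau_n)\in T$ put
$$\mu_\tau(fp_n)=\lim_k m_k(\tau_{k+1})(f\pi_n\cdots\pi_{k-1}).$$
By (3) the limit exists, and
$$|\mu_\tau(fp_n)-m_n(\tau_{n+1})(f)|\le2\epsilon_n\qquad(f\in\mathcal F_n).\tag{4}$$
By (2), $\mu_\tau$ is invariant. The map $\tau\mapsto\mu_\tau$ is affine and continuous. It is injective by (4), applied to the coordinates of $\lambda_n$.

For surjectivity let $\mu\in M(X)$ and put $\sigma_k=\mu(\lambda_kp_k)\in\Delta_k$. By (3),
$$|\mu(fp_k)-m_k(\sigma_{k+1})(f)|\le2\epsilon_k\qquad(f\in\mathcal F_k).$$
Along a subsequence, the images of $\sigma_k$ in each $\Delta_n$ converge to the coordinates of some $\tau\in T$. By (3) again, (4) holds with $\mu$ in place of $\mu_\tau$. Since $n$ can be taken arbitrarily large for each test function, $\mu=\mu_\tau$.

By (4) and the last requirement, every $\mu_\tau$ has full support. So $\alpha$ is minimal. □

For a compact connected abelian group $P$, let $\mathfrak p={\rm Hom}(\hat P,\mathbf R)$ and let $\exp:\mathfrak p\to P$ be reduction modulo $\mathbf Z$. The category argument below follows Glasner and Weiss [19].

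**Proposition 3.3.** *Let $(X,\alpha)$ be a system with the small boundary property. Let $P$ act freely on a compact space $X'$ with quotient map $\pi:X'\to X$. Let $\alpha'$ be a homeomorphism of $X'$ that commutes with $P$ and induces $\alpha$. For $f\in C(X,\mathfrak p)$ put*
$$\alpha_f(x')=\exp(f(\pi x'))\,\alpha'(x').$$
*Then for some $f$ in the closure $\mathcal B$ of the coboundaries $g\alpha-g$, the pair $(X',\alpha_f)$ is a system and a good extension of $X$.*

*Proof.* Let $\kappa\ne1$ be a character of $P$. Let $F\in C(X')$ satisfy $\|F\|\le1$ and $F(px')=\kappa(p)F(x')$. Let $\mathcal U(F,\epsilon)$ be the set of $f\in\mathcal B$ such that $|\mu(F)|<3\epsilon$ for every $\alpha_f$-invariant probability measure $\mu$. This set is open by compactness. We show that it is dense.

Adding $g\alpha-g$ to $f$ conjugates $\alpha_f$ by $x'\mapsto\exp(g(\pi x'))x'$. This replaces $F$ by another function of the same kind, so it suffices to approximate $f=0$. Choose $v\in\mathfrak p$ with $\kappa(\exp tv)=e^{2\pi it}$, and consider the coboundaries of functions $gv$ with $g$ real. Given $0<\delta<1$, we need $g\in C(X,\mathbf R)$ such that
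$$\|g\alpha-g\|\le\delta,\qquad|\mu(Fe^{2\pi i\,g\circ\pi})|<3\epsilon\quad\hbox{for all $\alpha'$-invariant }\mu.$$

Take $L>2/(\delta\epsilon^2)$ and put $b(l)=\min(l,L-1-l)$. The function
$$S(x,t)=\Big|\sum_{l=0}^{L-1}F(\alpha'^{\,l}x')e^{2\pi itb(l)}\Big|,\qquad x=\pi x',$$
is well defined and continuous. Each frequency occurs at most twice, so $\int_0^1S(x,t)^2dt\le2L$. Hence for each $x$ there is $t\in[0,\delta]$ with $S(x,t)<\epsilon L$. By compactness, one such $t$ serves on any set of small enough diameter.

By [22, Theorem 3.13], the small boundary property gives finitely many disjoint open towers with arbitrarily small levels and Følner shapes, whose complement has uniformly small measure. Cut the shapes into intervals of length $L$. We get open sets $V_j$ and numbers $t_j\in[0,\delta]$ such that $S(\cdot,t_j)<\epsilon L$ on $V_j$. The sets $\alpha^lV_j$, $0\le l<L$, are disjoint, and their union has measure greater than $1-\epsilon$ for all invariant measures.

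Since $M(X)$ is compact, this last property persists when the $V_j$ are replaced by suitable compact subsets. Let $\psi_j\in C_c(V_j,[0,1])$ equal $1$ on these subsets. Put
$$g(\alpha^lx)=\psi_j(x)t_jb(l)\qquad(x\in V_j,\ 0\le l<L),$$
and $g=0$ elsewhere. Then $\|g\alpha-g\|\le\delta$. The towers over the compact subsets contribute at most $\epsilon$ to the integral, and so does their complement. This proves density.

By Baire's theorem, some $f$ lies in $\mathcal U(F,1/n)$ for all $n$ and $\kappa$ and a countable dense set of such $F$. Then every $\alpha_f$-invariant measure is $P$-invariant. So the invariant measures are exactly the Haar lifts of the members of $M(X)$. They have full support, so $\alpha_f$ is minimal.

Finally, $X'$ is an inverse limit of locally trivial torus bundles over $X$. In a local trivialization, the product of a box and a set with null boundary has null boundary. This gives the small boundary property. □

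**Lemma 3.4.** *Let $X$ be a system with the small boundary property, and let $\pi:X'\to X$ be a factor map from a homeomorphism of a compact space. Suppose that $\pi$ is injective over the complement of a null set, and that the preimage of this complement is dense. Then $X'$ is a system and the extension is good.*

*Proof.* A nonempty closed invariant subset of $X'$ maps onto $X$, so it contains all one-point fibres. Hence $X'$ is minimal. Clearly $\pi_*$ is bijective.

Let $W_1,W_2\subset X'$ be open with $\overline{W_1}\subset W_2$. The set $Z=\pi(\overline{W_1})\cap\pi(X'\setminus W_2)$ is closed and null. Cover $\pi(\overline{W_1})\setminus Z$ by open sets that have null boundary and miss $\pi(X'\setminus W_2)$. We can take the cover countable and locally finite in $X\setminus Z$. Its union $V$ has null boundary. The open set $W_1\cup\pi^{-1}V$ lies between $W_1$ and $W_2$, and its boundary lies in $\pi^{-1}(Z\cup\partial V)$. □

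**Proposition 3.5.** *Let $X$ be a system with the small boundary property, and let $\mathcal U$ be a finite open cover of $X$. There is a good extension $\pi:X'\to X$ such that*

(i) *$\pi^{-1}\mathcal U$ has an open refinement in which no three sets meet;*

(ii) *$H^1(\Omega;R)\to H^1(\Omega';R)$ is an isomorphism for every abelian group $R$.*

*Proof.* Choose disjoint open sets $V_1,\dots,V_r$ with $\overline{V_j}\subset U_j\in\mathcal U$, such that the complement $Z$ of their union is null. Put $\sigma(x)=\{j:x\in\overline{V_j}\}$. This set is nonempty, and $\sigma(x')\subset\sigma(x)$ for $x'$ near $x$. Let $\Sigma$ be the complete graph on $\{1,\dots,r\}$, and let $\Sigma(x)$ be its complete subgraph on $\sigma(x)$. Define $f:X\setminus Z\to\Sigma$ by $f=j$ on $V_j$. We first modify $f$.

For each nonempty finite $J\subset\mathbf Z$, consider the pairs $(z,(w_n)_{n\in J})$ with $\alpha^nz\in Z$ and $w_n\in\Sigma(\alpha^nz)$ for all $n\in J$. Take a countable dense set of these pairs. List all the chosen pairs as $(J_i,z_i,w_i)$, each one infinitely often.

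Choose points $x_i$ in distinct orbits that miss $Z$. Take $x_i$ so close to $z_i$ that, for $n\in J_i$, the point $x=\alpha^nx_i$ satisfies
$$d(x,\alpha^nz_i)<1/i,\qquad\sigma(x)\subset\sigma(\alpha^nz_i),\qquad x\in U_j\ \hbox{ for }j\in\sigma(\alpha^nz_i).$$
These points form a closed discrete subset of $X\setminus Z$. Surround them by disjoint closed balls, each inside one $V_j$, on which the three conditions still hold. On the ball around $\alpha^nx_i$, use a bump function to move $f$ along a path in $\Sigma(\alpha^nz_i)$ so that $f(\alpha^nx_i)=w_{i,n}$. The new $f$ is continuous on $X\setminus Z$.

Put $\Phi(x)=\{f(x)\}$ for $x\notin Z$ and $\Phi(x)=\Sigma(x)$ for $x\in Z$. The graph of $\Phi$ is closed, so
$$X'=\{(x,(w_n)_{n\in\mathbf Z}):w_n\in\Phi(\alpha^nx)\}$$
is compact. It carries $\alpha$ together with the shift.

The points whose $X$-orbit misses $Z$ are dense in $X'$. Indeed, given $(x,w)$ and a finite set of coordinates, let $J$ consist of those coordinates $n$ with $\alpha^nx\in Z$. Suitable points $x_i$ with $J_i=J$ approximate $x$ and these coordinates. The other coordinates are approximated by continuity of $f$. By Lemma 3.4 the extension is good. The preimages under $w_0$ of the open stars of the vertices of $\Sigma$ give (i).

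The fibres of $\Omega'\to\Omega$ are products of connected graphs, so they are connected. By the Leray sequence the map in (ii) is injective, and its range consists of the classes that vanish on every fibre. For a given class, the set of points of $\Omega$ over which it vanishes is open and invariant under the suspension flow. This set is nonempty, since some fibres are points. By minimality it is all of $\Omega$. □

The last construction replaces the points of one orbit by continua, as in the classical examples of Floyd and Auslander; compare [12].

**Proposition 3.6.** *Let $X$ be a finite dimensional system, let $x_0\in X$, and let $Y$ be a finite dimensional compact connected space. There is a finite dimensional good extension $X'\to X$ with the following properties.*

(i) *The fibre $Y_k$ over $\alpha^kx_0$ is a copy of $Y$, and $\alpha:Y_k\to Y_{k+1}$ is the identity of $Y$. All other fibres are points.*

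(ii) *$K_j(C(X')\times\mathbf Z)=K_j(C(X)\times\mathbf Z)\oplus\tilde K^j(Y)$, and all traces vanish on $\tilde K^0(Y)$.*

*Proof.* Embed $Y$ in a cube. Since $Y$ is connected, there is a path $c_0$ in the cube, defined on $[0,\infty)$, such that both $c_0$ and the sequence $(c_0(n))$ have limit set $Y$. Put $c(t)=(c_0(t),1/(1+t))$ and $Y'=(Y\times\{0\})\cup c[0,\infty)$. Then $Y'$ is compact and connected. The difference $Y'\setminus Y$ is a half-line, so $K^*(Y')=K^*(Y)$.

Choose a proper map $\varphi:X\setminus\{x_0\}\to[0,\infty)$ that takes every positive integer value. Put $\Phi(x_0)=Y$ and $\Phi(x)=\{c(\varphi(x))\}$ for $x\ne x_0$. Define $X'$ as in the preceding proof. Then (i) holds and Lemma 3.4 applies.

Keeping only finitely many coordinates $w_n$ gives a space in which finitely many points of $X$ are replaced by copies of $Y$. Its dimension is at most $\max(\dim X,\dim Y)$, and hence so is that of $X'$. The subgroup $w_n^*\tilde K^*(Y')$ restricts isomorphically onto the reduced $K$-theory of one copy of $Y$, and trivially to the others. Comparing the exact sequences of the pairs and passing to the limit gives
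$$K^*(X')=K^*(X)\oplus\bigoplus_{n\in\mathbf Z}\tilde K^*(Y),$$
where $\alpha$ shifts the last summands. The Pimsner–Voiculescu sequence and the five lemma give the decomposition in (ii). The summand $\tilde K^0(Y)$ comes from virtual bundles of rank zero on $X'$, so traces vanish on it. □

## 4. Crossed products by the integers

We now prove the converse of Theorem 2.4. The essential case is that of a torsion free group $H$. We write $\hat H={\rm Hom}(H,\mathbf R/\mathbf Z)$, and $u^\perp$ for the annihilator of $u$. For a map $\chi$ into $\hat H$ and $h\in H$, put $\chi_h=e^{2\pi i\chi(\cdot)(h)}$.

A map is *semi-open* if the image of each nonempty open set has nonempty interior. Factor maps between minimal homeomorphisms are semi-open.

**Theorem 4.1.** *Let $(H,u,0,T,\rho)$ be an invariant with $H$ torsion free. There are a system $X$ with $\dim X\le1$ and $M(X)=T$, and a continuous map $\chi:\Omega\to\hat H$, such that*

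(i) *$h\mapsto[\chi_h]$ is an isomorphism $H\to K^1(\Omega)$, and $K^0(\Omega)=\mathbf Z$;*

(ii) *$\chi_u(x,s)=e^{2\pi is}$, and $\int{\rm var}\,\chi_h\,d\mu=\rho(h)(\mu)$ for all $h\in H$ and $\mu\in M(X)$;*

(iii) *$\chi$ restricts to a semi-open map of $X$ onto $u^\perp$.*

*Proof.* We first arrange (ii), (iii) and the first cohomology.

Let $H_0=H\cap\mathbf Qu$, and let $O$ be the dual of $H_0/\mathbf Zu$. Translation by the character $qu\mapsto q$ is a minimal rotation of $O$. If $O$ is infinite, let $X_0=O$. Otherwise let $X_0=O\times S^3$ be the tower of height $|O|$ over a minimal uniquely ergodic homeomorphism of $S^3$, which exists by [17]. Proposition 3.2 gives a finite dimensional system $X_1$ with $M(X_1)=T$ and a factor map $X_1\to O$. The fibres of this map are connected and have trivial first cohomology.

Every continuous affine function on $M(X_1)$ is given by integrating a continuous function on $X_1$. Using a basis of $H\otimes\mathbf Q$ that contains $u$, choose a continuous $v:X_1\to{\rm Hom}(H,\mathbf R)$ with
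$$v(x)(u)=1,\qquad\int v(x)(h)\,d\mu(x)=\rho(h)(\mu).$$
On $X_2=X_1\times_Ou^\perp$ consider the homeomorphism $(x,p)\mapsto(\alpha x,p+v(x))$. The group $H_0^\perp$ acts freely on $X_2$ with quotient $X_1$. It is connected because $H/H_0$ is torsion free. By Proposition 3.3 we can add to $v$ a limit of coboundaries, with values in ${\rm Hom}(H/H_0,\mathbf R)$, so that $X_2$ becomes a good extension. This does not affect the displayed equations.

Define $\chi:\Omega_2\to\hat H$ by $\chi((x,p),s)=p+sv(x)$. Then (ii) holds. So does (iii), because $X_1\to O$ is semi-open and $u^\perp\to O$ is open. The fibres of $\chi$ are copies of the fibres of $X_1\to O$. By the Leray sequence,
$$\chi^*:H\otimes R=H^1(\hat H;R)\to H^1(\Omega;R)\ \hbox{ is bijective for $R=\mathbf Z$ and all $R=\mathbf Z/p$},\tag{5}$$
where for the moment $\Omega=\Omega_2$. Properties (ii) and (iii) pass to all good extensions.

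Next we show that a system $X$ with (5) and the small boundary property has a good extension which satisfies (5) and for which $H^2(\Omega;\mathbf Z)\to H^2(\Omega';\mathbf Z)$ is zero. The idea is that of Sullivan's 1-minimal models.

Put $L=H^2(\Omega;\mathbf Z)$. By (5), reduction $H^1(\Omega;\mathbf Z)\to H^1(\Omega;\mathbf Z/p)$ is onto for every $p$. So $L$ is torsion free and $P=\hat L$ is connected. Write $L$ as an increasing union of finitely generated groups $L_n$. The inclusions $L_n\subset L$ classify principal $\hat L_n$-bundles over $\Omega$. Their inverse limit is a principal $P$-bundle $\Omega'\to\Omega$. Since $\Omega$ is connected, the Leray sequences of these torus bundles give in the limit the exact sequence
$$0\to H^1(\Omega;R)\to H^1(\Omega';R)\to L\otimes R\to H^2(\Omega;R)\to H^2(\Omega';R).$$
The map $L\otimes R\to H^2(\Omega;R)$ is the canonical one. It is injective by the universal coefficient theorem, and it is onto for $R=\mathbf Z$. So $\Omega'$ has the required cohomological properties.

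Let $X'$ be the part of $\Omega'$ over $X$. The pullback of $\Omega'$ to $X\times[0,1]$ is $P$-equivariantly isomorphic to $X'\times[0,1]$. Indeed, such an isomorphism is a section of a principal $P$-bundle that is already given over $X\times\{0\}$. It extends through the successive torus quotients by homotopy lifting. Thus $\Omega'$ is the mapping torus of a lift $\alpha'$ of $\alpha$ that commutes with $P$. Apply Proposition 3.3. The isotopy $\alpha_{tf}$ identifies the mapping torus of $\alpha_f$ with $\Omega'$ over $\Omega$. This is the desired extension.

Starting from $X_2$, apply this step and Proposition 3.5 alternately. Both preserve (5). Choose the covers so that, for each stage, covers of that stage of arbitrarily small mesh are eventually pulled back and treated. Let $X$ be the inverse limit.

Then $X$ is a good extension of $X_2$, and $\dim X\le1$. By continuity of cohomology, $H^1(\Omega;\mathbf Z)=H$ and $H^2(\Omega;\mathbf Z)=0$. Since $\Omega$ is connected and $\dim\Omega\le2$, we have $K^1(\Omega)=H^1(\Omega;\mathbf Z)$ and $K^0(\Omega)=\mathbf Z\oplus H^2(\Omega;\mathbf Z)$. This gives (i). □

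**Theorem 4.2.** *Let $A$ be a unital classifiable $C^*$-algebra.*

(i) *$A$ is the crossed product by a partial homeomorphism of a compact space if and only if it is stably finite and its invariant is split.*

(ii) *$A$ is the crossed product by a minimal homeomorphism of a compact space if and only if, in addition, $\mathbf Z$ is a direct summand of $K_1(A)$.*

*In both cases the space can be taken finite dimensional.*

*Proof.* Necessity is Theorem 2.4. For the converse let $(H\oplus N,u,G_1,T,\rho)$ be a split invariant.

Every pair of countable abelian groups is the $K$-theory of a finite dimensional locally compact space [5, Section 23.10]. Multiplying a suitable such space by $\mathbf R$ and adding a point at infinity, we get a finite dimensional compact connected $Y$ with $\tilde K^0(Y)=N$ and $K^1(Y)=G_1$.

Apply Theorem 4.1 to $(H,u,0,T,\rho|_H)$, and then Proposition 3.6 with this $Y$. By (1) and Proposition 2.3, the resulting classifiable algebras $A_y$ and $A_\emptyset$ have the invariants
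$$(H\oplus N,u,G_1,T,\rho)\qquad\hbox{and}\qquad(H\oplus N,u,\mathbf Z\oplus G_1,T,\rho).$$
The classification theorem finishes the proof. □

## 5. Torsion

To reach the invariants that are not split, we produce torsion from isotropy groups. Lemma 5.2 realizes a given torsion group by differences of characteristic functions. Lemma 5.3 tells us where to place these along an orbit. Throughout, $N$ is a countable abelian torsion group.

**Lemma 5.1.** *If $F\subset N$ is a finite subgroup, then $N$ is a finite direct sum of subgroups in each of which the projection of $F$ is cyclic.*

*Proof.* We may assume that $N$ is a $p$-group. Countable abelian $p$-groups are simply presented [9]. That is, $N$ has a presentation whose generators are the vertices of a forest of rooted trees, with the relations $px=0$ for a root and $px={\rm parent}(x)$ otherwise. Mark a finite set of vertices that is closed under taking parents and whose span contains $F$.

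Of any two rooted trees, one maps to the other by a map preserving roots and parents. To see this, compare their ordinal ranks, giving rank $\infty$ to a tree with an infinite branch.

Suppose that two marked vertices $x_1,x_2$ have the same parent, and that $f$ maps the subtree of $x_2$ to that of $x_1$. Replace each generator $w$ in the subtree of $x_2$ by $w-f(w)$. This gives a presentation of the same kind, in which that subtree has become a separate tree. Keep the old marks, and mark $f(w)$ whenever $w$ was marked. The marked vertices still span a group containing $F$.

Doing this level by level, we reduce the marked part of each original tree to a chain. Finitely many trees are detached, and their marked parts have smaller depth. By induction on the depth, we can make every marked part a chain. A chain spans a cyclic group. Take as summands the groups of the marked trees and the sum of the remaining ones. □

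Apply the lemma repeatedly. We get finite decompositions $N=\bigoplus_{v\in C_l}N_v$, each refining the one before, and elements $e_v\in N_v$ such that the groups $\bigoplus_{v\in C_l}\mathbf Ze_v$ increase to $N$. Let $a_v$ be the order of $e_v$. Write $e_v=\sum b_we_w$, summed over the successors $w$ of $v$, with integers $b_w\ge1$. Put $q_v=1$ on the first level and $q_w=q_v/b_w$ afterwards.

For $c=(v_l)$ in the compact space $C=\varprojlim C_l$, define subgroups of $\mathbf Q$ by
$$S_c=\bigcup_la_{v_l}q_{v_l}\mathbf Z\ \subset\ S'_c=\bigcup_lq_{v_l}\mathbf Z.$$
Both unions are increasing. They define open subbundles $S\subset S'$ of the group bundle $C\times\mathbf Q$, where $\mathbf Q$ is discrete. Let $M\subset M'$ be their groups of continuous sections. Then $M'/M=N$, the section $q_v1_v$ corresponding to $e_v$.

Let $Y=C\times[0,1]/C\times\{0\}$ be the cone over $C$. Let $t:\mathbf Z\to M'$ be a function with $t(0)=0$. For $w\in Y$ and $k,k'\in\mathbf Z$ put
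$$Q_w(k',k)=\begin{cases}\{0\}&\hbox{if $w$ is the apex},\\ S'_c&\hbox{if }w=(c,s),\ 0<s<1,\\ S_c+t(k')(c)-t(k)(c)&\hbox{if }w=(c,1).\end{cases}$$
For fixed $q\in\mathbf Q$, the condition $q\in Q_w(k',k)$ is open in $w$. For a finite set $I\subset\mathbf Z$ containing $0$, let $\mathcal C_I$ be the groupoid on $I\times Y$ whose arrows from $(k,w)$ to $(k',w)$ are the elements of $Q_w(k',k)$. Let $1_k$ be the characteristic function of $\{k\}\times Y$.

**Lemma 5.2.** *We have $K_1(C^*(\mathcal C_I))=0$ and $K_0(C^*(\mathcal C_I))\cong\mathbf Z\oplus N$, where $[1_k]$ corresponds to $(1,t(k)+M)$. These isomorphisms are compatible with enlarging $I$.*

*Proof.* The algebras $C^*(S)$ and $C^*(S')$ are inductive limits of finite sums of copies of $C^*(\mathbf Z)$. Both have $K_0=C(C,\mathbf Z)$. Their $K_1$-groups are $M$ and $M'$, a section $m$ corresponding to its unitary $u_m$.

The algebra $C^*(\mathcal C_I)$ consists of the $f\in C([0,1],M_I(C^*(S')))$ such that
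$$f(0)\in M_I(\mathbf C),\qquad f(1)_{k'k}\in u_{t(k')}C^*(S)u_{t(k)}^*.$$
Consider the six-term sequence of evaluation at the two endpoints. One boundary map is $\mathbf Z\oplus C(C,\mathbf Z)\to C(C,\mathbf Z)$, $(n,g)\mapsto g-n$, which is onto with kernel $\mathbf Z$. The other is the inclusion $M\to M'$. Hence $K_1=0$ and $K_0=\mathbf Z[1_0]\oplus M'/M$.

The projections $1_k$ and $1_0$ are equivalent by $e_{k0}$ at one endpoint and by $u_{t(k)}e_{k0}$ at the other. So $[1_k]-[1_0]$ is the image of $[u_{t(k)}]$, up to a sign that we absorb into the isomorphism. Compatibility holds because all these algebras have the same full corner at $1_0$. □

Now let $(G_0,u,G_1,T,\rho)$ be any invariant. Let $N$ be the torsion subgroup of $G_0$, and put $H=G_0/N$. We denote the image of $u$ in $H$ by $u$ as well.

**Lemma 5.3.** *Let $X$ be a system and $\chi:X\to u^\perp\subset\hat H$ a continuous surjection. Suppose that $\chi(y)=0$ and that $\chi$ maps neighbourhoods of $y$ to neighbourhoods of $0$. Let $x_0\in X$. There are a set $J\subset\mathbf Z\setminus\{0\}$, unbounded in both directions, and generators $(n_k)_{k\in J}$ of $N$, such that $\alpha^kx_0\to y$ as $|k|\to\infty$ in $J$ and the following holds. If*
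$$E=\{(h,r)\in H\times c_0(J,\mathbf R):\ r_k\equiv\chi(\alpha^kx_0)(h)\bmod\mathbf Z\},$$
$$E_0=\{(0,r)\in E:\ \textstyle\sum r_kn_k=0\},$$
*then there is an isomorphism $G_0\cong E/E_0$ taking $u$ to the class of $(u,0)$.*

Note that $(0,r)\in E$ means that $r$ is a finitely supported sequence of integers.

*Proof.* Choose generators $\nu_1,\nu_2,\dots$ of $N$, and let $L\subset\bigoplus_{\mathbf N}\mathbf Z$ be the group of relations among them. The divisible group $c_0(\mathbf N,\mathbf R)/L$ contains $N$. So the identity of $N$ extends to a homomorphism $\psi:G_0\to c_0(\mathbf N,\mathbf R)/L$ with $\psi(u)=0$. Modulo $\mathbf Z$, the coordinates of $\psi$ are characters $\omega_j\in u^\perp$, and $\omega_j\to0$.

Let $X=W_0\supset W_1\supset\cdots$ be a basis of open neighbourhoods of $y$. Choose $l_j\to\infty$ with $\omega_j\in\chi(W_{l_j})$, and put $\omega_{j,0}=\omega_j$. Given $\omega_{j,l}\in\chi(W_{l_j+l})$, choose an integer $k=k(j,l)$ such that
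$$\alpha^kx_0\in W_{l_j+l},\qquad\omega_{j,l+1}:=\omega_{j,l}-\chi(\alpha^kx_0)\in\chi(W_{l_j+l+1}).$$
Both half-orbits of $x_0$ are dense. So these integers can be taken distinct and nonzero, with infinitely many of each sign. Let $J$ be their set and put $n_{k(j,l)}=\nu_j$.

Let $g\in G_0$ have image $h$ in $H$. Choose real lifts $s_{j,l}$ of $\omega_{j,l}(h)$ that tend to $0$ as $j+l\to\infty$, such that $(s_{j,0})_j$ represents $\psi(g)$. Put $r_{k(j,l)}=s_{j,l}-s_{j,l+1}$. Then $(h,r)\in E$. By telescoping, its class modulo $E_0$ does not depend on the choices.

The resulting homomorphism $G_0\to E/E_0$ is the identity on the subgroup $N$ and on the quotient $H$. So it is an isomorphism, and it takes $u$ to $(u,0)$. □

We also need a group that contains $\mathbf Q$ and is invisible in $K$-theory. Acyclic groups are used for a related purpose in [10].

**Lemma 5.4.** *There is a countable torsion free amenable group $\Gamma\supset\mathbf Q$ such that $\mathbf C\to C^*(\Gamma)$ is a $KK$-equivalence.*

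*Proof.* Put $\Gamma_0=\mathbf Q$. Consider the sequences in $\Gamma_n^{\mathbf Z}$ that are trivial near $-\infty$ and constant near $+\infty$. Let $\Gamma_{n+1}$ be the semidirect product of this group by the shift, and embed $\Gamma_n$ at coordinate $0$. The union $\Gamma$ is torsion free and locally solvable.

For $g\in\Gamma_n$, let $\psi(g)$ be the sequence that equals $g$ at the positive coordinates and is trivial elsewhere. The homomorphism $\psi$ has range commuting with $\Gamma_n$, and the shift conjugates $\psi(g)$ to $g\psi(g)$. So $\Gamma$ is binate, and binate groups are acyclic [3]. By [21], $K_*(C^*(\Gamma))=K_*(B\Gamma)=K_*(\mathbf C)$. The UCT gives the assertion. □

## 6. Crossed products by partial actions

Fix an invariant $(G_0,u,G_1,T,\rho)$ and keep the notation of Section 5. We first build a groupoid with the right $K$-theory, and then remove its isotropy almost everywhere.

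Apply Theorem 4.1 to $H=G_0/N$. Then apply Proposition 3.6 with a space having $\tilde K^0=0$ and $K^1=G_1$. We get a system $X$ with $M(X)=T$, $K^1(\Omega)=H$ and $\tilde K^0(\Omega)=G_1$, and a map $\chi$ that is semi-open on $X$.

For closed $F\subset X$, the set $\chi^{-1}(\partial\chi(F))$ is nowhere dense in $X$. Choose $y$ outside these sets as $F$ runs over the closures of a countable basis. Then $\chi$ maps neighbourhoods of $y$ to neighbourhoods of $\chi(y)$ in $u^\perp$. Subtracting a constant from $\chi$, we may assume that $\chi(y)=0$.

Choose $x_0$ outside the orbit of $y$ and apply Lemma 5.3. Define $t:\mathbf Z\to M'$ by $t(0)=0$, letting $t(k)-t(k-1)$ be a lift of $n_k$ for $k\in J$ and $0$ otherwise.

Finally apply Proposition 3.6 at $x_0$ with the cone $Y$ of Section 5, and call the new system $X$ again. Since $Y$ is contractible, $K^*(\Omega)$ is unchanged. We write the points of $Y_k$ as $(k,w)$ with $w\in Y$. For $n\ge0$ the set
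$$D_n=\{y\}\cup\bigcup\{Y_k:k\in J,\ |k|>n\}$$
is closed. Let $\mathcal R_n\subset X\times\mathbf Z$ be the groupoid of $A_{D_n}$.

The wreath product $\Lambda=\Gamma\wr\mathbf Z$ acts on $X$ through $\alpha$. We write the arrows of its transformation groupoid as $(x,m,g)$ with $g\in\bigoplus_{\mathbf Z}\Gamma$. Such an arrow goes from $x$ to $\alpha^mx$, and $g_l$ is thought of as attached to $\alpha^lx$. Thus
$$(\alpha^mx,m',g')(x,m,g)=(x,\ m+m',\ (g'_{l-m}g_l)_l).$$
Let $\mathcal H_n$ be the open subgroupoid of the arrows such that $(x,m)\in\mathcal R_n$, and $(x,l)\in\mathcal R_n$ whenever $g_l$ is nontrivial. Let $\mathcal G_n\subset\mathcal H_n$ be the subgroupoid defined by the further condition
$$g_{-k}\in Q_w(k+m,k)\qquad\hbox{if }x=(k,w)\in Y_k.\tag{6}$$

The relation $\mathcal R_n$ cuts the sequence of the sets $Y_k$ into finite segments. Let $I_n\subset\mathbf Z$ index the segment containing $Y_0$, and put $F_n=\bigcup_{k\in I_n}Y_k$. This set is closed and $\mathcal H_n$-invariant. On every other segment $t$ is constant and $g_{-k}$ is trivial, so (6) holds automatically. Hence $\mathcal G_n$ and $\mathcal H_n$ agree off $F_n$, and $\mathcal G_n$ is open. Put $\mathcal G=\bigcup_n\mathcal G_n$.

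For $(h,r)\in E$, choose $\tilde r\in C(\Omega,\mathbf R)$ equal to $r_k$ on $Y_k$ for $k\in J$, and to $0$ at $y$. Then $\chi_he^{-2\pi i\tilde r}$ equals $1$ on $D_0$, and Proposition 2.3 turns it into a class in $K_0(A_{D_0})$. This class does not depend on $\tilde r$. Taking $g$ trivial embeds $\mathcal R_0$ in every $\mathcal G_n$ as an open subgroupoid. So we obtain homomorphisms
$$\phi_n:E\to K_0(C^*(\mathcal G_n)),\qquad\phi:E\to K_0(C^*(\mathcal G)).$$

**Proposition 6.1.** *The map $\phi$ is onto with kernel $E_0$, and $\phi(u,0)=[1]$. Moreover $K_1(C^*(\mathcal G))\cong G_1$.*

*Proof.* We first show that $A_{D_n}\to C^*(\mathcal H_n)$ is an isomorphism on $K$-theory.

Let $B$ be the algebra of the arrows of $\mathcal H_n$ with $m=0$. It is the inductive limit of the subalgebras in which $g$ is supported in a given finite set. For each of these, $X$ is stratified by finitely many locally closed sets $W$ over which the algebra is $C_0(W)\otimes C^*(\Gamma)^{\otimes j}$ for some $j$. By Lemma 5.4, $C_0(U)\to C_0(U)B$ is an isomorphism on $K$-theory for every open $U$. Now $C^*(\mathcal H_n)$ is the crossed product of $B$ by a partial automorphism extending the one that defines $A_{D_n}$. Exel's sequence and the five lemma prove the claim.

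Over $F_n$ the two algebras are
$$C^*(\mathcal H_n|F_n)=M_{I_n}(C(Y))\otimes C^*(\Gamma)^{\otimes I_n},$$
$$C^*(\mathcal G_n|F_n)=C^*(\mathcal C_{I_n})\otimes C^*(\Gamma)^{\otimes(I_n\setminus\{0\})}.$$
By Lemmas 5.2 and 5.4 both have $K_1=0$, and on $K_0$ the inclusion is the projection $\mathbf Z\oplus N\to\mathbf Z$. The groupoids agree off $F_n$, so $C^*(\mathcal G_n)$ is the pullback of this inclusion along $C^*(\mathcal H_n)\to C^*(\mathcal H_n|F_n)$. The Mayer–Vietoris sequence gives $K_1(C^*(\mathcal G_n))\cong K_1(A_{D_n})$ and an exact sequence
$$0\to N\to K_0(C^*(\mathcal G_n))\to K_0(A_{D_n})\to0,$$
in which the kernel is identified with $N$ by restriction to $F_n$.

An element of this kernel restricts to zero on $F_{n+1}\setminus F_n$. So by Lemma 5.2 the connecting maps are the identity on $N$. The limit of the $A_{D_n}$ is $A_y$. By (1) we get $K_1(C^*(\mathcal G))\cong G_1$ and an exact sequence
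$$0\to N\to K_0(C^*(\mathcal G))\to H\to0.$$
By naturality of $\Psi$, the image of $\phi(h,r)$ in $H$ is $h$. Also $\phi(u,0)=[1]$.

It remains to compute $\phi(0,\delta_k)$ for $k\in J$. Take $n\ge|k|$. The corresponding $\tilde r$ vanishes on $D_n$, so the class is zero in $K_0(A_{D_n})$.

The algebra $C^*(\mathcal R_0|F_n)$ is a sum of matrix algebras over $C(Y)$, one for each segment. Since $Y$ is contractible, a class in its $K_0$ is determined by its ranks. Apply the trace formula of Proposition 2.3 to the matrix traces. It shows that our class has rank $1$ on the segment beginning at $k$, rank $-1$ on the segment ending at $k-1$, and rank $0$ on the others. By Lemma 5.2, $\phi_n(0,\delta_k)$ therefore restricts on $F_n$ to
$$[1_k]-[1_{k-1}]=(0,n_k).$$
Thus $\phi(0,r)=\sum r_kn_k\in N$. Since the $n_k$ generate $N$, the proposition follows. □

Put $G=(\mathbf Z\wr\Lambda)\times\mathbf Z$. This is a countable torsion free amenable group, and it does not depend on the invariant. We come to the main theorem.

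**Theorem 6.2.** *Every unital stably finite classifiable $C^*$-algebra is isomorphic to $C(\tilde X)\times_{\tilde\alpha}G$ for a minimal, topologically free partial action $\tilde\alpha$ of $G$ on a compact metrizable space $\tilde X$.*

*Proof.* An open subgroupoid of a transformation groupoid that contains all the units is the groupoid of a partial action. So $\mathcal G$, built from the invariant of the given algebra, is the groupoid of a partial action of $\Lambda$ on $X$. It has the same orbits as the groupoid of $A_y$. Hence it is minimal, and its simplex of invariant measures is $T$.

Let $W$ be the system given by Theorem 4.1 for $H=\mathbf Z$, $u=1$ and a one-point simplex. Let $\mathcal W$ be the groupoid obtained by breaking one of its orbits. By classification, $C^*(\mathcal W)\cong\mathcal Z$.

The group $\mathbf Z\wr\Lambda$ acts on $W^\Lambda\times X$. Here $\bigoplus_\Lambda\mathbf Z$ acts coordinatewise on $W^\Lambda$, and $\Lambda$ acts by the shift and by its action on $X$. Let $\tilde{\mathcal G}$ be the open subgroupoid of the arrows whose $\Lambda$-component lies in $\mathcal G$ and whose $\mathbf Z$-components lie in $\mathcal W$. Its algebra is the partial crossed product
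$$C^*(\tilde{\mathcal G})=(\mathcal Z^{\otimes\Lambda}\otimes C(X))\times\Lambda.$$

The groupoid $\tilde{\mathcal G}$ is minimal. Its invariant probability measures are the products $m^\Lambda\times\mu$, where $m$ is the invariant measure of $W$ and $\mu\in T$.

An element with nontrivial $\Lambda$-component has a null set of fixed points. Indeed, at a fixed point infinitely many disjoint pairs of coordinates must agree, and $m$ has no atoms. The other nontrivial elements have no fixed points. The measures have full support, so the action is topologically free. Thus $C^*(\tilde{\mathcal G})$ is simple with trace simplex $T$.

We claim that $C^*(\mathcal G)\to C^*(\tilde{\mathcal G})$ is an isomorphism on $K$-theory. By [1], the partial action on $C(X)$ is Morita equivalent to the restriction of a global action on an algebra $B$ to an ideal whose translates generate $B$. Our inclusion then corresponds, under Morita equivalence, to
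$$B\times\Lambda\to(\mathcal Z^{\otimes\Lambda}\otimes B)\times\Lambda.$$
The equivariant map $B\to\mathcal Z^{\otimes\Lambda}\otimes B$ is an isomorphism on $K$-theory. For a torsion free amenable group, such a map induces an isomorphism on the $K$-theory of the crossed products [21], [8]. This proves the claim.

By Proposition 6.1 and Lemma 5.3, $C^*(\tilde{\mathcal G})$ has $K$-theory $(G_0,u,G_1)$. By Proposition 2.3, the trace belonging to $\mu$ takes at $\phi(h,r)$ the value
$$\int{\rm var}\,\chi_h\,d\mu-\int(\tilde r\circ\alpha-\tilde r)\,d\mu=\rho(h)(\mu).$$
So $C^*(\tilde{\mathcal G})$ has the given invariant.

The groupoid $\tilde{\mathcal G}\times\mathcal W$ belongs to a minimal, topologically free partial action of $G$. Its algebra $C^*(\tilde{\mathcal G})\otimes\mathcal Z$ is classifiable and has the same invariant. By the classification theorem it is isomorphic to the given algebra. □

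**Corollary 6.3.** *Every unital classifiable $C^*$-algebra is the crossed product of a commutative $C^*$-algebra by a partial action of a discrete group. Hence it is the algebra of an untwisted Hausdorff étale groupoid, and it is the crossed product of a commutative $C^*$-algebra by an action of an inverse semigroup.*

*Proof.* Such an algebra is either stably finite or a Kirchberg algebra. The first case is Theorem 6.2. Buss and Kranz [6] show that every unital Kirchberg algebra satisfying the UCT comes from a partial action on a totally disconnected space. The last assertion follows from Sieben's theorem [28], which identifies any partial crossed product with a crossed product of the same coefficient algebra by an inverse semigroup action. □

**Example 6.4.** Take $H=\mathbf Z$ and $u=1$ in Theorem 4.1. The algebra $A_y$ has no nontrivial projections, so $X$ is connected. Thus for every metrizable Choquet simplex, the classifiable algebra with that trace simplex and the $K$-theory of $\mathbf C$ comes from a partial homeomorphism of a one-dimensional continuum.

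**Example 6.5.** Let $G_0=\mathbf Z\oplus\mathbf Z/2$, $u=(2,1)$ and $G_1=0$, and let $T$ be a point. If this invariant were split, then $H$ would have index at most two. It would contain $(2,0)$ as well as $u$, and hence the torsion element $(0,1)$. So the corresponding algebra is a partial crossed product by $G$, but it does not come from any partial homeomorphism. The algebra with $u=(2,0)$ does come from one.

We have not treated nonunital algebras. We also do not know whether the partial action in Theorem 6.2 can be made free, or whether $G$ can be replaced by $\mathbf Z$. By Theorem 2.4, such a partial action of $\mathbf Z$ could not in general be generated by a single partial homeomorphism.
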